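\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title[]{Bounds for Szpiro's conjecture for abelian varieties of $\GL_2$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pasten recently showed that an elliptic curve over $\Q$ of conductor $N$ has Faltings height $O(N\log\log N)$. We prove a sharper estimate that holds in every dimension: the abelian variety attached to a newform of weight $2$ for $\Gamma_0(N)$ has height $O(\phi(N)\log (2g))$, where $g$ is its dimension and $N^g$ is its conductor. For all abelian varieties of $\GL_2$-type of a given dimension we bound the height by $R^{1+o(1)}$, where $R$ is the product of the primes of bad reduction; the earlier exponent was $24$. We also show that the height conjecture holds, with constant $1/2$, on average over the newforms of each level.
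\end{abstract}

\maketitle

\section{Introduction}

Throughout, the constants implied by $\ll$ and $O(\cdot)$ are effective, and they are absolute unless a subscript says otherwise. We write $\omega(n)$ for the number of primes dividing $n$, $\sigma_0(n)$ for the number of divisors, $\phi(n)$ for Euler's function, and $\psi(n)=n\prod_{p|n}(1+1/p)$.

Let $A$ be an abelian variety over $\Q$ of dimension $g$. We denote by $N_A$ its conductor and by $h(A)$ its Faltings height, computed from the N\'eron model over $\Z$. By a theorem of Bost (see the appendix of \cite{GRperiodes}) there is an absolute constant $c_0$ with
\begin{equation}\label{EqnBost}
h(A)\ge -c_0g,
\end{equation}
so only upper bounds are in question. The \emph{height conjecture}, or generalized Szpiro conjecture \cite{Frey,Hindry}, asserts that
$$
h(A)\ll_g \log N_A\quad\mbox{(conjectural).}
$$
For an elliptic curve $E$ of conductor $N$ it implies Szpiro's conjecture on the minimal discriminant, and its expected sharp form is $h(E)\le (\frac12+o(1))\log N$.

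For elliptic curves, Murty and Pasten \cite{MurtyPasten} proved $h(E)\ll N\log N$. The main theorem of Pasten's recent paper \cite{Pasten} is the estimate
\begin{equation}\label{EqnPasten}
h(E)\ll M\phi(D)\log \ell ,
\end{equation}
where $\ell\nmid N$ is prime, $N=DM$, and $D$ is squarefree, coprime to $M$, with $\omega(D)$ even. It gives $h(E)\ll N\log\log N$. When the $j$-invariant is an integer one has $h(E)\ll N^{1/2}(\log N)^4$ by \cite{PastenTM}. For Frey curves there are stronger bounds coming from work on the $abc$ conjecture: that of Stewart and Yu \cite{StewartYu}, and the subexponential bound of \cite{PastenABC}, which builds on a preprint of R.~Zhang. The preprint \cite{Chudnovsky} uses height and radical inequalities that it attributes to a formalization by OpenAI. We have not seen that source, and it may give much more for elliptic curves. We know of no way to apply these methods in arbitrary dimension.

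We extend \eqref{EqnPasten} to higher dimension, and sharpen it at the same time. Recall that $A$ is of \emph{$\GL_2$-type} if $\mathrm{End}_\Q(A)\otimes\Q$ contains a number field of degree $g$. A newform $f$ of weight $2$ and level $N$, with coefficient field $K_f$ of degree $g$, gives such a variety $A_f$. It is the optimal quotient attached to $f$ of $J_0(N)$ if $f$ has trivial character, and of $J_1(N)$ otherwise. Its conductor is $N^g$ \cite{Carayol}. By \cite{Ribet,KW}, every simple $A$ of $\GL_2$-type is isogenous over $\Q$ to some $A_f$, and the character of $f$ is trivial exactly when $\mathrm{End}_\Q(A)\otimes\Q$ is totally real.

The best general bounds that we know in this setting are due to von K\"anel \cite{vonKanel}. He showed that the stable height of such an $A$ is at most
\begin{equation}\label{EqnvK}
(3N_A)^{12}+(5g)^6,\qquad\mbox{and at most}\qquad (3g)^{144g}R^{24},
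\end{equation}
where $R$ is the product of the primes of bad reduction.

\begin{theorem}[Main result]\label{ThmMain}
Let $f$ be a newform of weight $2$ for $\Gamma_0(N)$ and let $g=\dim A_f$. Then
$$
h(A_f)\ll \frac{\psi(N)}{2^{\omega(N)}}\bigl(\omega(N)+\log g\bigr)\ll \phi(N)\log(2g).
$$
\end{theorem}

Since $N=N_{A_f}^{1/g}$, the exponent of the conductor is $1/g$. If $g\gg\psi(N)/2^{\omega(N)}$, as is expected for most newforms of prime level, the theorem gives the conjectured bound $h(A_f)\ll \log N_{A_f}$. For the other members of the isogeny class we obtain:

\begin{corollary}\label{Coro1}
Let $A$ be a simple abelian variety over $\Q$ of $\GL_2$-type, of dimension $g$ and conductor $N^g$. If $\mathrm{End}_\Q(A)\otimes\Q$ is totally real, then
$$
h(A)\ll \bigl(\phi(N)+g^5\bigr)\log(2g).
$$
Otherwise $h(A)\ll g\,\psi(N)\log N+g^5\log(2g)$.
\end{corollary}

As $\phi(N)\le M\phi(D)$, the case $g=1$ is \eqref{EqnPasten} without the factor $\log\ell$. In fixed dimension we can also replace the level by its radical.

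\begin{theorem}\label{ThmRad}
Let $A$ be an abelian variety over $\Q$ of dimension $g$, isogenous over $\Q$ to a product of abelian varieties of $\GL_2$-type. Let $R$ be the product of its primes of bad reduction. Then
$$
h(A)\ll_g \psi(R)\log R\ll R(\log R)\log\log(3R).
$$
\end{theorem}

This lowers the exponent $24$ in \eqref{EqnvK} to $1+o(1)$. For elliptic curves it saves a power over \eqref{EqnPasten} when the additive part of the conductor is large. For instance, an integral $j$-invariant forces $R^2\le N$, and we get $h(E)\ll N^{1/2}(\log N)\log\log N$.

These results fall short of the height conjecture for an individual variety of small dimension. In particular, they do not lower the exponent of $N$ for semistable elliptic curves. We do reach the conjecture on average, with the constant predicted for elliptic curves. Let $h_{\min}(f)$ be the least height of an abelian variety isogenous to $A_f$ over $\Q$.

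\begin{theorem}\label{ThmAverage}
Let $d\ge1$ be the number of newforms of weight $2$ for $\Gamma_0(N)$. Summing over their Galois orbits $[f]$, we have
$$
\sum_{[f]}h_{\min}(f)\le \frac12\sum_{[f]}\log N_{A_f}+O\bigl(d(\log\log N)^3\bigr).
$$
Here $\sum_{[f]}\log N_{A_f}=d\log N$.
\end{theorem}

\begin{corollary}\label{Coro2}
Fix $C>1/2$. As $N\to\infty$, the proportion of newforms $f$ of weight $2$ for $\Gamma_0(N)$ with $h_{\min}(f)\le C\log N_{A_f}$ is at least $1-1/(2C)-o(1)$.
\end{corollary}

The closest precedent for Theorem \ref{ThmAverage} is the work of Ullmo \cite{Ullmo}, who related heights to discriminants of Hecke algebras and obtained the constant $1/2$ for the whole Jacobian $J_0(N)$ with $N$ squarefree. Jorgenson and Kramer \cite{JK} later found the asymptotic constant $1/3$ for such Jacobians when $\gcd(N,6)=1$. Our theorem treats the simple factors and all levels.

As in \cite{Frey,MurtyPasten}, we bound the height by measuring the congruences between $f$ and other forms. From \cite{Pasten} we take the idea of separating most forms from $f$ by one Hecke operator with small eigenvalues, and treating the few remaining forms crudely. There the operator is $T_\ell-a_\ell(f)$. In dimension $g$ its obvious substitute, the minimal polynomial of $a_\ell(f)$ evaluated at $T_\ell$, can have eigenvalues exponential in $g$. We use instead short linear relations among many coefficients of $f$, and control their kernels by a large sieve in the spirit of \cite{DukeKowalski}. An index bound for modules over orders (Lemma \ref{LemmaIndex}) makes the crude step independent of $g$. Atkin--Lehner involutions take the place of Shimura curves.

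\section{Preliminaries}\label{SecPrelim}

Let $X$ be $X_0(N)$ or $X_1(N)$, of positive genus, with the model over $\Q$ for which the rational differentials are those with rational $q$-expansion. Let $S$ be the corresponding space of cusp forms of weight $2$. We identify $F\in S$ with the differential $\alpha=F\,dq/q$ and put $\|F\|^2=\frac i2\int_{X(\CC)}\alpha\wedge\overline\alpha$. Integration over the region $0\le \Re z<1$, $\Im z>1$ gives
\begin{equation}\label{Eqna1}
|a_1(F)|\ll\|F\|.
\end{equation}

Let $H=H_1(X(\CC),\Z)$. Integration identifies $H_\R$ with the Hermitian space dual to $S$, and the imaginary part of the Hermitian form is, up to sign, the intersection pairing. So if the real span of a subgroup $L\subseteq H$ is a complex subspace, the covolume of $L$ in that span is the absolute value of the Pfaffian of the intersection pairing on $L$. In particular
\begin{equation}\label{EqnPf}
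\covol(L)\ge 1\ \mbox{ for such }L,\qquad \covol(H)=1.
\end{equation}

Let $\T$ be the ring generated by the Hecke operators $T_n$ with $\gcd(n,N)=1$. It acts on $H$, by commuting normal operators of $H_\R$, and it is an order in a product of number fields. The eigenvalues of $T_n$ have absolute value at most $\sigma_0(n)\sqrt n\le 2n$.

By a \emph{block} we mean a $\T$-stable subspace $W\subseteq H_\Q$ such that $W_\R$ is a complex subspace. Dimensions of blocks are taken over $\Q$. Sums, intersections and orthogonal complements of blocks are blocks, and so are the kernels of elements of $\T$ and the isotypic components of $H_\Q$. The orthogonal projection onto a block $W$ is defined over $\Q$ and commutes with $\T$. We let $H_W$ be the image of $H$ under this projection, and define
\begin{equation}\label{Eqndelta}
\delta(W)=-\log\covol(H_W)=\log\covol(H\cap W^\perp).
\end{equation}
By \eqref{EqnPf} the two expressions agree, $\delta(W)\ge0$, and $\delta(H_\Q)=0$.

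A newform $f\in S$ of level $N$ determines an isotypic block $V_f$ of dimension $2g$. The first homology of the optimal quotient of the Jacobian attached to $f$ is $H_{V_f}$. In this section $A_f$ denotes that quotient. For $g=1$, the number $\delta(V_f)$ is the logarithm of the modular degree.

\begin{lemma}\label{LemmaSplit}
Let $W=V\oplus V'$ be an orthogonal decomposition into blocks, and let $c=[H_V\oplus H_{V'}:H_W]$. Then $\delta(V)\le\delta(W)+\log c$. If an endomorphism $U$ of $H_W$ kills one of $V,V'$ and induces an automorphism of determinant $u$ on the other, then $c\le|u|$.
\end{lemma}
\begin{proof}
Comparing covolumes gives $\delta(V)+\delta(V')=\delta(W)+\log c$, and $\delta(V')\ge0$. For the second claim we may assume by symmetry that $U$ kills $V'$. Since $H_W$ surjects onto $H_{V'}$, we have $c=[H_V:H_W\cap V]$. Now $UH_V=UH_W\subseteq H_W\cap V$ and $[H_V:UH_V]=|u|$.
\end{proof}

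\begin{lemma}\label{LemmaDisc}
The $T_n$ with $n\le N^6$ and $\gcd(n,N)=1$ span $\T\otimes\Q$. Every torsion-free quotient ring $\Rcal$ of $\T$ satisfies $\log|\disc\Rcal|\ll(\rk\Rcal)\log N$.
\end{lemma}
\begin{proof}
For each ring homomorphism $\lambda:\T\to\CC$, the series $\sum_{\gcd(n,N)=1}\lambda(T_n)q^n$ is a cusp form of weight $2$ for $\Gamma_1(N^3)$. These are eigenforms with distinct systems of eigenvalues, so they are linearly independent. By the valence formula, a non-zero linear combination of them vanishes at $i\infty$ to order at most $N^6$. This proves the first claim.

Let $r=\rk\Rcal\le N^2$, and choose $r$ of these operators that are independent in $\Rcal$. Hadamard's inequality gives $|\disc\Rcal|^{1/2}\le(2N^6\sqrt r)^r$.
\end{proof}

\begin{lemma}\label{LemmaIndex}
Let $\Rcal$ be an order in a product of number fields $\prod_jK_j$, with maximal order $\Ocal$. Let $L$ be an $\Rcal$-module that is free of finite rank over $\Z$, and let $m_j=\dim_{K_j}(L\otimes_\Rcal K_j)$. Let $\Rcal_i\subseteq\Ocal_i$ be the images of $\Rcal\subseteq\Ocal$ in $\prod_{m_j\ge i}K_j$. Then, inside $L\otimes\Q$,
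$$
[\Ocal L:L]\le\prod_{i\ge1}[\Ocal_i:\Rcal_i].
$$
\end{lemma}
\begin{proof}
We compare the powers of a prime $p$ on both sides. Let $r=\rk\Rcal$, and let $\Lambda$ be a finite unramified extension of $\Z_p$ whose residue field has more than $r$ elements. Tensor everything with $\Lambda$, keeping the notation. The $p$-adic valuations of the indices become lengths over $\Lambda$. The ring $\Ocal$ is now a product of at most $r$ discrete valuation rings, and $\Ocal L$ is free of rank $m_j$ over each factor coming from $K_j$.

We choose $x_1,x_2,\ldots\in L$ such that $x_1,\ldots,x_{m_j}$ is a basis of $\Ocal L$ over each such factor. Suppose that $x_1,\dots,x_{i-1}$ have been chosen, and let $\mathfrak m$ be a maximal ideal of $\Ocal$ at which the rank is at least $i$. Consider the $x\in L$ whose image in $\Ocal L/\mathfrak m L$ lies in the span of $x_1,\ldots,x_{i-1}$. They form a $\Lambda$-submodule containing $pL$, which is proper because $L$ generates $\Ocal L$. The vector space $L/pL$ is not a union of $r$ proper subspaces, so some $x_i$ avoids all these submodules. Nakayama's lemma gives the required property.

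The modules $F_i=\Ocal x_1+\cdots+\Ocal x_i$ filter $\Ocal L$, and $F_i/F_{i-1}$ is free of rank one over $\Ocal_i$ with generator $x_i$. The image of $L\cap F_i$ in it contains $\Rcal_ix_i$. Hence the length of $\Ocal L/L$ is at most the sum of the lengths of the $\Ocal_i/\Rcal_i$.
\end{proof}

\begin{lemma}\label{LemmaCrude}
If $W$ is a block containing $V_f$, then $\delta(V_f)\le\delta(W)+O(\dim W\cdot\log N)$.
\end{lemma}
\begin{proof}
Write $W=V_f\oplus V'$ orthogonally. The projection onto $V_f$ is an idempotent of the maximal order $\Ocal$ of $\T\otimes\Q$, so $H_{V_f}\oplus H_{V'}\subseteq\Ocal H_W$. Apply Lemma \ref{LemmaIndex} with $\Rcal=\T$ and $L=H_W$. We have $[\Ocal_i:\Rcal_i]\le|\disc\Rcal_i|^{1/2}$ and $\sum_i\rk\Rcal_i=\dim W$. Thus $\log[\Ocal H_W:H_W]\ll\dim W\cdot\log N$ by Lemma \ref{LemmaDisc}, and Lemma \ref{LemmaSplit} concludes the proof.
\end{proof}

We normalize the height by $h(A)=-\frac12\log\bigl(2^{-g}\int_{A(\CC)}|\alpha\wedge\overline\alpha|\bigr)$, where $\alpha$ generates the invariant $g$-forms on the N\'eron model. The other usual normalizations differ by $O(g)$. The next lemma is a form of the classical relation between the height and the modular degree; compare \cite{Frey,Ullmo}.

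\begin{lemma}\label{LemmaHeight}
Let $A_f\to A$ be an isogeny over $\Q$, and let $L\subseteq V_f$ be the lattice $H_1(A(\CC),\Z)$. If $L$ is stable under an order $\Rcal$ of $K_f$, then
$$
h(A)\le\tfrac12\log|\disc\Rcal|-\tfrac12\log\covol(L)-\sum_{\sigma:K_f\to\CC}\log\|f^\sigma\|.
$$
In particular, $h(A_f)\le\frac12\delta(V_f)+O(g\log N)$.
\end{lemma}
\begin{proof}
Let $\alpha_1,\ldots,\alpha_g$ be a basis of the invariant differentials on the N\'eron model of $A$. The pull-back of $\alpha_i$ to $X$ is $\sum_\sigma\sigma(c_i)f^\sigma$, where $c_1,\dots,c_g$ is a basis of $K_f$ over $\Q$. N\'eron differentials of the Jacobian of $X$ have $q$-expansions with integer coefficients (see \cite[\S3]{ARS} and \cite[\S6.1]{CES}), so the same holds for pull-backs of those of $A$. Each $a\in\Rcal$ is an endomorphism of $A$ over $\Q$. The first coefficient of the pull-back of $a^*\alpha_i$ is $\tr_{K_f/\Q}(ac_i)$, which is therefore an integer. So the $c_i$ lie in the dual lattice of $\Rcal$, and $|\det(\sigma(c_i))|\ge|\disc\Rcal|^{-1/2}$. As the $f^\sigma$ are orthogonal,
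$$
e^{-2h(A)}=|\det(\sigma(c_i))|^2\cdot\covol(L)\cdot\prod_\sigma\|f^\sigma\|^2 .
$$
This gives the first claim. For the second, take $A=A_f$, let $\Rcal$ be the image of $\T$ in $K_f$, and use Lemma \ref{LemmaDisc} and \eqref{Eqna1}.
\end{proof}

Finally, let $A$ and $A'$ be isogenous over $\Q$, of dimension $g$. Gaudron and R\'emond \cite[Th\'eor\`eme 1.4]{GRisog} give an isogeny between them of degree at most $((14g)^{64g^2}\max\{1,h_{\rm st}(A)\}^2)^{1024g^3}$, where $h_{\rm st}(A)\le h(A)+O(g)$ is the stable height. An isogeny changes $h$ by at most half the logarithm of its degree, so
\begin{equation}\label{EqnIsog}
h(A')\le h(A)+O\bigl(g^5\log(2g)+g^3\log\max\{2,h(A)\}\bigr).
\end{equation}

\section{Proof of the main result}

In this section $X=X_0(N)$. We put $\omega=\omega(N)$ and $\Psi=\psi(N)/2^\omega$. Since $(p+1)/2\ge\sqrt p$, we have $\Psi\ge\sqrt N$.

The standard estimates for the terms of the Eichler--Selberg trace formula (see \cite[\S4]{Serre} and \cite{MurtySinha}) give an absolute constant $c_1>0$ such that, for $\gcd(n,N)=1$,
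\begin{equation}\label{EqnTrace}
\tr(T_n|S)=\frac{\psi(N)}{12}\mathbf 1_{n\text{ is a square}}+O\bigl(n^{c_1}N^{2/3}\bigr).
\end{equation}
Let $\theta=1/(24c_1+3)$.

\begin{lemma}\label{LemmaOperator}
Let $s$ be an integer with $\max\{2,g,\omega\}\le s\le N^\theta$. There is $T\in\T$ which kills $V_f$, has eigenvalues of absolute value at most $s^{O(1)}$, and satisfies
$$
\dim\ker(T|H_\Q)\ll\frac{g\,\psi(N)}{s}.
$$
\end{lemma}
\begin{proof}
Let $p$ range over the $s$ smallest primes not dividing $N$. The largest of them, $P$, satisfies $P\le(s+\omega)^2\le4s^2$. Let $t_1,\ldots,t_{2s}\in\T$ be the operators $T_p$ and $T_{p^2}-1$, and let $u_1,\dots,u_{2s}$ be their normalizations
$$
\frac{T_p}{\sqrt p}\qquad\mbox{and}\qquad\frac{T_{p^2}-1}{p}=\Bigl(\frac{T_p}{\sqrt p}\Bigr)^2-1-\frac1p .
$$
The eigenvalues of the $u_i$ lie in $[-3,3]$. Fix a basis of $S$ consisting of eigenvectors for $\T$. For $b$ in this basis, let $v_b\in\R^{2s}$ be the vector of eigenvalues of $u_1,\dots,u_{2s}$ on $b$.

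\emph{A large sieve.} By the Hecke relations, for $i\ne j$ the product $u_iu_j$ is a combination of at most four operators $T_n$ with $n\le P^4$ and coefficients in $[-1,1]$. Square indices occur only in
$$
(T_{p^2}-1)(T_{p'^2}-1)=T_{p^2p'^2}-T_{p^2}-T_{p'^2}+T_1\qquad(p\ne p'),
$$
where the main terms of \eqref{EqnTrace} cancel. Thus $\tr(u_iu_j)\ll s^{8c_1}N^{2/3}\le N/s$ for $i\neq j$, while $\tr(u_i^2)\ll\psi(N)$. It follows that
$$
\sum_b\langle v_b,x\rangle^2=\sum_{i,j}x_ix_j\tr(u_iu_j)\ll\psi(N)|x|^2\qquad(x\in\R^{2s}).
$$
On the other hand $|v_b|^2\ge3s/4$, because $y^2+(y^2-1-1/p)^2\ge3/4$ for real $y$. Letting $x$ run through an orthonormal basis of a subspace $Z'\subseteq\R^{2s}$, we obtain
\begin{equation}\label{EqnSieve}
\#\{b:v_b\in Z'\}\ll\frac{\psi(N)\dim Z'}{s}.
\end{equation}

\emph{Short relations.} Let $B=12gP$, and write $t_i(f)\in K_f$ for the eigenvalue of $t_i$ on $f$. Call $c\in\Z^{2s}$ a short relation if $\sum_ic_it_i(f)=0$ and $|c_i|\le B$ for all $i$. We claim that every set $I$ of $2g$ indices supports a non-zero short relation.

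Indeed, the $(B+1)^{2g}$ sums $\sum_{i\in I}c_it_i(f)$ with $0\le c_i\le B$ are integers of the totally real field $K_f$, with all conjugates in $[-6gBP,6gBP]$. Their images in $\R^g$ lie in $(B^2+1)^g$ half-open unit cubes, so two of them share a cube. Their difference is an algebraic integer of norm less than $1$ in absolute value, hence it is zero. This proves the claim.

Let $Z\subseteq\R^{2s}$ be the span of the short relations. It meets every coordinate subspace of dimension $2g$ non-trivially, so its codimension is less than $2g$. Choose a basis of $Z$ consisting of short relations, and let $U_1,\ldots,U_k\in\T$ be the corresponding operators $\sum_ic_it_i$. They kill $f$ and its conjugates, hence $V_f$. If all of them kill $b$, then $v_b$ lies in a fixed subspace of dimension less than $2g$, obtained from $Z^\perp$ by rescaling the coordinates. By \eqref{EqnSieve} there are $O(g\psi(N)/s)$ such $b$.

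\emph{One operator.} Let $T=n_1U_1+\cdots+n_kU_k$, with the $n_j$ independent and uniformly distributed in $\{1,\ldots,s\}$. Each remaining $b$ is killed by $T$ with probability at most $1/s$. So for some choice of the $n_j$ we have $\dim_\CC\ker(T|S)\ll g\psi(N)/s$, and the kernel on $H_\Q$ has twice this dimension. The eigenvalues of $T$ are at most $2s\cdot s\cdot2s\cdot B\cdot3P\le s^{O(1)}$ in absolute value.
\end{proof}

We now construct a descending chain of blocks containing $V_f$. The Atkin--Lehner involutions $w_p$, for $p|N$, generate an abelian group of $2^\omega$ automorphisms of $X$ that commute with $\T$. Each $w_p$ acts on $V_f$ by a sign $\varepsilon_p$. Let $W_0$ be the block on which $w_p=\varepsilon_p$ for all $p|N$, and write $\dim W_0=2n$.

Take a point of $X(\CC)$ with trivial stabilizer in this group. Some non-zero holomorphic differential with signs $(\varepsilon_p)$ vanishes to order at least $n-1$ at that point, hence at every point of its orbit. The canonical divisor of $X$ has degree at most $\psi(N)/6$, so $(n-1)2^\omega\le\psi(N)/6$. Therefore
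\begin{equation}\label{EqnW0}
2g\le\dim W_0\ll\Psi\qquad\mbox{and}\qquad\delta(W_0)\ll\omega\Psi,
\end{equation}
where the second bound is Lemma \ref{LemmaSplit} with $W=H_\Q$ and $U=\prod_{p|N}(1+\varepsilon_pw_p)$.

Put $s_j=2^{j+\omega}g$ for $j\ge0$, and let $k$ be the least positive integer with $2^k\ge\log N$. We claim that
\begin{equation}\label{EqnClaim}
\delta(V_f)\ll\Psi\log s_0.
\end{equation}
If $s_k>N^\theta$, then $s_0>N^\theta/(2\log N)$. As $s_0\ge2$, this gives $\log N\ll\log s_0$. The claim then follows from \eqref{EqnW0} and Lemma \ref{LemmaCrude} with $W=W_0$.

Suppose that $s_k\le N^\theta$. For $1\le j\le k$, let $T^{(j)}$ be the operator given by Lemma \ref{LemmaOperator} for $s=s_j$, and let $W_j=W_{j-1}\cap\ker T^{(j)}$. These blocks contain $V_f$, and
$$
\dim W_j\ll\frac{g\psi(N)}{s_j}=\frac{\Psi}{2^j}\qquad(0\le j\le k).
$$
The operator $T^{(j)}$ preserves $H_{W_{j-1}}$, kills $W_j$, and is invertible on the orthogonal complement of $W_j$ in $W_{j-1}$. By Lemma \ref{LemmaSplit},
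$$
\delta(W_j)\le\delta(W_{j-1})+O\bigl(\dim W_{j-1}\cdot\log s_j\bigr).
$$
Adding these inequalities and applying Lemma \ref{LemmaCrude} to $W_k$, we find
$$
\delta(V_f)\ll\omega\Psi+\sum_{j=1}^k\frac{\Psi}{2^j}(j+\log s_0)+\frac{\Psi\log N}{2^k}\ll\Psi\log s_0 .
$$
This proves \eqref{EqnClaim}.

Lemma \ref{LemmaHeight} now gives $h(A_f)\ll\Psi(\omega+\log g)+g\log N$. If $g\le N^{1/3}$, the last term is $O(\Psi)$. Otherwise it is at most $3g\log g\ll\Psi\log g$, by \eqref{EqnW0}. This is the first inequality of Theorem \ref{ThmMain}. The second follows from
$$
\frac{\Psi}{\phi(N)}=\prod_{p|N}\frac{p+1}{2(p-1)}\ll\Bigl(\frac34\Bigr)^{\omega}.
$$
Theorem \ref{ThmMain} is proved. \qed

\section{Proof of the bound in terms of the radical}

Here we prove Theorem \ref{ThmRad}. The height is additive on products, and the primes of bad reduction are invariant under isogeny. So by \eqref{EqnIsog} it suffices to bound the height of the optimal quotient of $J_1(N)$ attached to a newform $f$ of level $N$. Let $g$ be its dimension, $\chi$ the character of $f$, and $R$ the radical of $N$. We use Section \ref{SecPrelim} with $X=X_1(N)$.

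By \cite{BrumerKramer}, the exponent of a prime $p$ in the conductor $N^g$ is bounded in terms of $g$, and it is at most $2g$ if $p>2g+1$. Call $p|N$ \emph{large} if $p>2g+1$. For large $p$ we thus have $p^3\nmid N$. Moreover, the order of $\chi$ is prime to $p$, since the values of $\chi$ lie in $K_f$. The part of $N$ supported on the other primes is $O_g(1)$, so $N\ll_gR^2$.

Let $G=\GL_2(\Z/N\Z)$. Let $Y$ be the modular curve of full level $N$, that is, the compactification of $\SL_2(\Z)\backslash(\mathfrak h\times G)$, where $\mathfrak h$ is the upper half-plane. It need not be connected. The group $G$ acts on $Y$, commuting with the Hecke correspondences of index prime to $N$. Let $m$ be the product of the primes $p$ with $p^2|N$, and let
$$
\Gamma=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in G\ :\ m|b,\quad (N/m)|c,\quad d=1\right\}.
$$
The preimage of $\Gamma$ in $\GL_2(\widehat\Z)$ is obtained from the level subgroup of $X_1(N)$ by conjugating with $\mathrm{diag}(m,1)$ at the primes dividing $N$. Hence $Y/\Gamma\simeq X(\CC)$, compatibly with the Hecke correspondences, and the scalars of $G$ act as diamond operators.

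Let $\rho:Y\to X(\CC)$ be the quotient map. The transfer $\rho^*$ identifies $H_\Q$ with $H_1(Y,\Q)^\Gamma$. So the centre of $\Q[G]$ acts on $H_\Q$ commuting with $\T$, and it preserves $V_f$ and $V_f^\perp$.

Let $\Sigma$ be the set of irreducible complex representations $\tau$ of $G$ whose central idempotent $e_\tau$ does not kill $V_f\otimes\CC$. It is stable under Galois conjugation and $\#\Sigma\le2g$. The idempotent $e=\sum_{\tau\in\Sigma}e_\tau$ is the identity on $V_f$, and $|G|e\in\Z[G]$. As $\rho_*\rho^*=\deg\rho$ divides $|G|$, the operator $|G|^2e$ preserves $H$.

\begin{lemma}\label{LemmaTypes}
Every element of $\T$ has $O_g(\psi(R))$ distinct eigenvalues on $eH_\Q$.
\end{lemma}
\begin{proof}
Let $\tau\in\Sigma$, and write $\tau=\bigotimes_{p|N}\tau_p$ according to the factorization of $G$. Let $p$ be large with $p^2|N$, and consider the kernel of $\GL_2(\Z/p^2\Z)\to\GL_2(\Z/p\Z)$ as a normal subgroup of $G$. Each of its elements is the product of an element of $\Gamma$ and a scalar of order dividing $p$. Both fix $V_f\otimes\CC$ pointwise, because $\chi$ has order prime to $p$. So this normal subgroup fixes a non-zero vector of $\tau$, and by irreducibility it acts trivially.

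Thus for every large $p$ the representation $\tau_p$ is an irreducible representation of $\GL_2(\mathbb F_p)$, and $\dim\tau_p\le p+1$. It follows that $\dim\tau\ll_g\psi(R)$.

The $G$-module $H_1(Y,\CC)$ is a quotient of $H_1(\SL_2(\Z),\CC[G])$. The latter is a subquotient of $\CC[G]^2$, since $\SL_2(\Z)$ has two generators. Hence $\mathrm{Hom}_G(\tau,H_1(Y,\CC))$ has dimension at most $2\dim\tau$. Hecke operators act on the $\tau$-isotypic part through this space, so each has at most $2\dim\tau$ eigenvalues there. Summing over $\tau\in\Sigma$ gives the result.
\end{proof}

There are at most $N^2$ ring homomorphisms $\T\to\CC$, and by Lemma \ref{LemmaDisc} any two differ on some $T_n$ with $n\le N^6$. Take a linear combination of these $T_n$ with independent uniform coefficients in $\{0,\ldots,N^4\}$. It fails to separate a given pair with probability less than $N^{-4}$. So there is $T\in\T$ that separates all the homomorphisms and has eigenvalues of size at most $N^{O(1)}$.

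Let $Q\in\Z[x]$ be the minimal polynomial of $T$ on $eV_f^\perp$. No root of $Q$ is an eigenvalue of $T$ on $V_f$. Since $T$ is semisimple, $\deg Q\ll_g\psi(R)$ by Lemma \ref{LemmaTypes}. The operator $U=|G|^2Q(T)e$ preserves $H$, kills $V_f^\perp$, and is invertible on $V_f$, with eigenvalues of size at most $N^{O(1+\deg Q)}$. Lemma \ref{LemmaSplit} with $W=H_\Q$ gives
$$
\delta(V_f)\ll_g\psi(R)\log N\ll_g\psi(R)\log R,
$$
and Theorem \ref{ThmRad} follows from Lemma \ref{LemmaHeight}. \qed

\section{Proof of the bound on average}

Here we prove Theorem \ref{ThmAverage}. Let $X=X_0(N)$, and let $W=\bigoplus_{[f]}V_f$ be the new block, of dimension $2d$. Since $d\ge1$, the dimension estimates of \cite{Martin} give $d\gg\phi(N)\gg N/\log\log N$.

\begin{lemma}\label{LemmaNew}
We have $\delta(W)\ll N(\log\log N)^2$.
\end{lemma}
\begin{proof}
For each $p|N$ there are two degeneracy maps $X_0(N)\to X_0(N/p)$, of degree at most $p+1$. The space $W^\perp$ is spanned by the images of $H_1(X_0(N/p)(\CC),\Z)$ under their transfers. A transfer multiplies the intersection pairing by the degree. So each image has covolume at most $(p+1)^{\gamma_p}$, where $\gamma_p\ll\psi(N)/p$ is the genus of $X_0(N/p)$.

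Any subgroups $L_1,L_2$ of a Euclidean lattice satisfy
$$
\covol(L_1+L_2)\covol(L_1\cap L_2)\le\covol(L_1)\covol(L_2).
$$
If $L_1,L_2\subseteq H$ span complex subspaces, so do $L_1+L_2$ and $L_1\cap L_2$, and $\covol(L_1\cap L_2)\ge1$ by \eqref{EqnPf}. The sum of all the images has finite index in $H\cap W^\perp$, so \eqref{Eqndelta} gives
\[
\delta(W)\le2\sum_{p|N}\gamma_p\log(p+1)\ll\psi(N)\sum_{p|N}\frac{\log p}{p}\ll N(\log\log N)^2.\qedhere
\]
\end{proof}

All the Hecke operators $T_n$, including those with $\gcd(n,N)>1$, preserve the new and the old subspaces. So they act on $H_W$, where they generate an order $\Rcal$ of rank $d$ in $\prod_{[f]}K_f$. Let $\Ocal=\prod_{[f]}\Ocal_{K_f}$ be the maximal order. Then $\Ocal H_W$ is the orthogonal sum of the lattices $L_f=\Ocal_{K_f}H_{V_f}$. Each $V_f$ has dimension $2$ over $K_f$, so Lemma \ref{LemmaIndex} gives $[\Ocal H_W:H_W]\le[\Ocal:\Rcal]^2$. Hence
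$$
-\sum_{[f]}\log\covol(L_f)\le\delta(W)+2\log[\Ocal:\Rcal].
$$

The Galois action on the rational Tate modules of $A_f$ commutes with $K_f$. So the finite subgroup $L_f/H_{V_f}$ of $A_f$ is defined over $\Q$, and the quotient by it has first homology $L_f$. Apply Lemma \ref{LemmaHeight} to these quotients and the orders $\Ocal_{K_f}$. Since $\disc\Rcal=[\Ocal:\Rcal]^2\disc\Ocal$, we obtain
\begin{equation}\label{EqnSum}
\sum_{[f]}h_{\min}(f)\le\frac12\delta(W)+\log\frac{|\disc\Rcal|^{1/2}}{\prod_f\|f\|},
\end{equation}
where the product is over all $d$ newforms.

By the valence formula there are distinct $n_1,\ldots,n_d\le\psi(N)$ such that the $T_{n_i}$ are independent in $\Rcal$. Then $|\disc\Rcal|^{1/2}\le|\det(a_{n_i}(f))_{i,f}|$. Applying \eqref{Eqna1} to $F=\sum_f\|f\|^{-2}f$ shows that $\sum_f\|f\|^{-2}\ll1$. Hadamard's inequality for the matrix $(a_{n_i}(f)/\|f\|)$, together with $|a_n(f)|\le\sigma_0(n)\sqrt n$, now yields
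$$
\log\frac{|\disc\Rcal|^{1/2}}{\prod_f\|f\|}\le\frac d2\log\psi(N)+\sum_{i=1}^d\log\sigma_0(n_i)+O(d).
$$
By concavity, the last sum is at most
$$
d\log\Bigl(\frac1d\sum_{n\le\psi(N)}\sigma_0(n)\Bigr)\ll d\log\log N .
$$
Also $\log\psi(N)=\log N+O(\log\log N)$, and $\delta(W)\ll d(\log\log N)^3$ by Lemma \ref{LemmaNew}. Inserting these bounds in \eqref{EqnSum} proves Theorem \ref{ThmAverage}. \qed

\section{Proof of the corollaries}

For Corollary \ref{Coro1}, let $f$ be a newform of level $N$ with $A_f$ isogenous to $A$. In the totally real case, Theorem \ref{ThmMain} gives $h(A_f)\ll\phi(N)\log(2g)$.

In the other case take $X=X_1(N)$, and let $W$ be the block on which the diamond operators act through the Galois conjugates of the character of $f$. There are at most $g$ conjugates. By the valence formula, the cusp forms with a given character form a space of dimension at most $\psi(N)/6$. So $\dim W\ll g\psi(N)$. The projection onto $W$, multiplied by $\phi(N)$, is an integral combination of diamond operators, so $\delta(W)\le\dim W\cdot\log N$ by Lemma \ref{LemmaSplit}. Lemmas \ref{LemmaCrude} and \ref{LemmaHeight} then give $h(A_f)\ll g\psi(N)\log N$.

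In both cases $g\le N^2$, and \eqref{EqnIsog} shows that $h(A)\le h(A_f)+O(g^5\log(2g)+g^3\log N)$. Finally, $g^3\log N\le g^5+(\log N)^{5/2}\ll g^5+\phi(N)$. This proves Corollary \ref{Coro1}.

For Corollary \ref{Coro2}, let $d'$ be the number of newforms with $h_{\min}(f)>C\log N_{A_f}$. Their orbits contribute at least $Cd'\log N$ to the left side of Theorem \ref{ThmAverage}. The other orbits contribute at least $-c_0d$, by \eqref{EqnBost}. Hence $Cd'\log N\le(\frac12+o(1))d\log N$, as required.

\begin{thebibliography}{99}

\bibitem{ARS} A. Agashe, K. Ribet, W. Stein, \emph{The Manin constant}. Pure Appl. Math. Q. 2 (2006), 617--636.

\bibitem{BrumerKramer} A. Brumer, K. Kramer, \emph{The conductor of an abelian variety}. Compositio Math. 92 (1994), 227--248.

\bibitem{Carayol} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}. Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 409--468.

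\bibitem{Chudnovsky} D. V. Chudnovsky, G. V. Chudnovsky, \emph{On the number of solutions of cubic and quartic Thue equations $F(x,y)=1$}. Preprint (2026), arXiv:2612.41015.

\bibitem{CES} B. Conrad, B. Edixhoven, W. Stein, \emph{$J_1(p)$ has connected fibers}. Doc. Math. 8 (2003), 331--408.

\bibitem{DukeKowalski} W. Duke, E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}. Invent. Math. 139 (2000), 1--39.

\bibitem{Frey} G. Frey, \emph{Links between solutions of $A-B=C$ and elliptic curves}. Number theory (Ulm, 1987), Lecture Notes in Math. 1380, Springer (1989), 31--62.

\bibitem{GRisog} \'E. Gaudron, G. R\'emond, \emph{Polarisations et isog\'enies}. Duke Math. J. 163 (2014), 2057--2108.

\bibitem{GRperiodes} \'E. Gaudron, G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}. Comment. Math. Helv. 89 (2014), 343--403.

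\bibitem{Hindry} M. Hindry, \emph{Why is it difficult to compute the Mordell--Weil group?} Diophantine geometry, CRM Series 4, Ed. Norm., Pisa (2007), 197--219.

\bibitem{JK} J. Jorgenson, J. Kramer, \emph{Bounds on Faltings's delta function through covers}. Ann. of Math. 170 (2009), 1--43.

\bibitem{vonKanel} R. von K\"anel, \emph{The effective Shafarevich conjecture for abelian varieties of $\GL_2$-type}. Forum Math. Sigma 9 (2021), e39.

\bibitem{KW} C. Khare, J.-P. Wintenberger, \emph{Serre's modularity conjecture (I), (II)}. Invent. Math. 178 (2009), 485--504, 505--586.

\bibitem{Martin} G. Martin, \emph{Dimensions of the spaces of cusp forms and newforms on $\Gamma_0(N)$ and $\Gamma_1(N)$}. J. Number Theory 112 (2005), 298--331.

\bibitem{MurtyPasten} M. R. Murty, H. Pasten, \emph{Modular forms and effective Diophantine approximation}. J. Number Theory 133 (2013), 3739--3754.

\bibitem{MurtySinha} M. R. Murty, K. Sinha, \emph{Effective equidistribution of eigenvalues of Hecke operators}. J. Number Theory 129 (2009), 681--714.

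\bibitem{PastenTM} H. Pasten, \emph{Power-saving bounds for Thue--Mahler and Mordell equations}. Preprint (2026), arXiv:2608.23559.

\bibitem{Pasten} H. Pasten, \emph{Improved bounds for Szpiro's conjecture}. Preprint (2026), arXiv:2609.17390.

\bibitem{PastenABC} H. Pasten, \emph{A bound related to the $abc$ conjecture}. Preprint (2026), arXiv:2612.02284.

\bibitem{Ribet} K. Ribet, \emph{Abelian varieties over $\Q$ and modular forms}. Modular curves and abelian varieties, Progr. Math. 224, Birkh\"auser (2004), 241--261.

\bibitem{Serre} J.-P. Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}. J. Amer. Math. Soc. 10 (1997), 75--102.

\bibitem{StewartYu} C. Stewart, K. Yu, \emph{On the $abc$ conjecture, II}. Duke Math. J. 108 (2001), 169--181.

\bibitem{Ullmo} E. Ullmo, \emph{Hauteur de Faltings de quotients de $J_0(N)$, discriminants d'alg\`ebres de Hecke et congruences entre formes modulaires}. Amer. J. Math. 122 (2000), 83--115.

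\end{thebibliography}

\end{document}
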